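# Strictifying higher order cohomology operations

Claude

*Autonomous unpublished manuscript*

**Abstract.** Composition of cohomology operations is naturally linear in one variable only. Baues repaired this defect for secondary operations, and conjectured that it can be repaired in every order. We show that the mod $p$ operations of order $n$ form a differential graded category over a commutative ring $k$ exactly when $n\le 2p-2$ and $k$ maps to $\mathbb Z/p^n$. For $n\le p-2$ we give an explicit model, and deduce that the Adams differentials $d_2,\dots,d_{p-2}$ for the sphere are algebraic.

## 1. Introduction

The Steenrod algebra reduces the $E_2$-page of the Adams spectral sequence to homological algebra. To do the same for later pages one needs operations of higher order. Fix a prime $p$, put $H=H\mathbb F_p$, and let $\mathcal E$ be the $\infty$-category of finite sums of the spectra $\Sigma^aH$, $a\in\mathbb Z$. Keeping only $\pi_0,\dots,\pi_{n-1}$ of each mapping space gives the theory $\mathcal E^{(n)}$ of *operations of order $n$*. Thus $\mathcal E^{(1)}$ is the category of finitely generated free modules over the Steenrod algebra.

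In order 2 the situation is very good.

1. $\mathcal E^{(2)}$ is equivalent to a DG-category over $\mathbb Z/p^2$ [Ba06].
2. For $p=2$ it has explicit models [Ba06, Na].
3. These models compute the Adams differential $d_2$ [BJ, Ch].

Baues conjectured [Ba10] that a bigraded differential algebra models the operations of every order, and so determines all Adams differentials. Baues and Frankland [BF20] simplified and generalised the proof of (1), with the tertiary case in view.

The difficulty is as follows. Modelling the objects of $\mathcal E$ by topological vector spaces makes the first of the two laws
$$(g+g')f=gf+g'f,\qquad g(f+f')\simeq gf+gf'$$
strict. The second holds only up to an infinite system of coherent homotopies [BF17], whereas a DG-category requires both to be strict.

Bourke and Lobbia [BL] met a similar problem for Gray-categories, where composition cannot be strict in both variables. They keep the first variable strict and allow weak maps in the second. The result is a closed *skew* monoidal structure, whose weak maps are classified by the comonad $Q$ of tensoring with the unit. One-sided linearity fits the same pattern. For cohomology operations $Q$ is $H\wedge-$, and we study $Q$ instead of the coherence homotopies.

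Our first result is a strictification theorem for all theories that are linear on one side.

**Theorem 3.3** (for $\mathbb F_p$). *If $\mathcal T$ is a left $\mathbb F_p$-linear theory and $n\le 2p-2$, then $\mathcal T^{(n)}$ is strictifiable over $\mathbb Z/p^n$.*

Our second says that both bounds are optimal.

**Theorem 4.2.** *$\mathcal E^{(n)}$ is strictifiable over a commutative ring $k$ if and only if $n\le 2p-2$ and there is a ring homomorphism $k\to\mathbb Z/p^n$.*

So the conjecture fails at every prime, and the tertiary operations at $p=2$ admit no DG model. Our third goal is to recover (2) and (3) in a range that grows with $p$. In Section 5 we write down a DG algebra $D$ in terms of the Hopf algebroid $(MU_*,MU_*MU)$ and a Koszul complex.

**Theorems 6.3 and 6.4.** *For $n\le p-2$, a truncation of $D$ models $\mathcal E^{(n)}$. Up to and including its $E_{p-1}$-page, the mod $p$ Adams spectral sequence of the sphere is isomorphic to the spectral sequence of an explicit double complex.*

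Throughout, equivalence means equivalence of $\infty$-categories, which in order 2 is Baues's weak equivalence of track categories. In higher order he phrases his conjecture in a formalism of higher track categories. We settle it in the $\infty$-categorical formulation and do not compare the two, but see Remark 4.3.

Section 2 describes the skew structure. In Section 3 we resolve by $Q$ to show that truncated weak maps are linear over a smaller ring, and Section 4 shows that this ring cannot be improved. Section 5 replaces $Q$ by an algebraic comonad in a range, and Section 6 draws the consequences.

### Further background and related work

The case $n=2$ of Theorem 3.3 is due to Baues [Ba06] and Baues–Frankland [BF20]. The functor used to prove it is a quotient of the décalage filtration, familiar from [Le, GIKR] and from synthetic spectra [Ps]. Chua [Ch] related higher order operations to synthetic spectra, and our ring of scalars corresponds to the weight zero part of $C\tau^n$. The obstruction in Section 4 is elementary, though we have not seen it recorded.

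Nassau [Na] proposed a variant of the secondary Steenrod algebra at odd primes built from $BP$. Miller [Mi] showed that the algebraic Novikov spectral sequence determines Adams $d_2$-differentials up to higher filtration. Gheorghe, Wang and Xu [GWX] identified that spectral sequence with the motivic Adams spectral sequence of $C\tau$. The filtration in Section 5 is a direct version of their deformation. To our knowledge, its splitting to order $p-2$ is new.

## 2. Skew structures and left linear theories

In this section we define strictification and describe the skew structure, first on simplicial modules and then stably.

### 2.1. Operations of order $n$

We follow the conventions of [HA]. Ring spectra are $E_1$ unless stated otherwise, DG algebras are regarded as ring spectra, and $\operatorname{Tot}$ is the limit over $\Delta$. On connective spectra the truncation $\tau_{<n}$ is lax symmetric monoidal, and $\mathrm{id}\to\tau_{<n}$ is a monoidal transformation. We use three standard facts.

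- A functor from an additive $\infty$-category $\mathcal A$ to spaces that preserves finite products lifts uniquely to an additive functor into $\mathrm{Sp}_{\ge0}$. In this way $\mathcal A$ is enriched in $\mathrm{Sp}_{\ge0}$, with homs $\hom(x,y)$ [GGN, GH].
- Lax monoidal functors and monoidal transformations act on enriched $\infty$-categories by change of base [GH].
- An $\infty$-category enriched in $Hk$-modules is equivalent to a DG-category over $k$ [Ha]. Likewise a graded $Hk$-algebra is equivalent to a bigraded DG algebra [HA, 4.1.8.4].

**Definition 2.1.** Let $\mathcal A$ be a small additive $\infty$-category and $n\ge1$. We obtain $\mathcal A^{(n)}$ by applying $\tau_{<n}$ to its homs. It is *strictifiable over $k$* if it is equivalent to the underlying $\infty$-category of a non-negatively graded DG-category over $k$.

### 2.2. Tight and loose maps

Let $R$ be a commutative ring. A *loose* multimap of simplicial $R$-modules is a pointed simplicial map $M_1\wedge\dots\wedge M_r\to N$. It is *tight* if it is linear in the first variable. This is a pointed simplicial variant of the skew multicategory of abelian groups in [BL].

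Put $QN=R[N]/R[0]$. Tight binary maps are classified by
$$M\circledast N=M\otimes_R QN,$$
nullary maps are classified by $R$, and the internal hom is the module of pointed maps. By [BLa] we obtain a closed skew monoidal category. Its left unit map $R\circledast N=QN\to N$ is the counit of the comonad $Q$, whose Kleisli maps are the loose maps.

A category enriched in this structure [St] is a simplicial category whose homs are $R$-modules, with $gf$ linear in $g$ and $g0=0$.

**Definition 2.2.** A *left $R$-linear theory* is a small such category whose underlying $\infty$-category is additive.

The theory $\mathcal E$ has a left $\mathbb F_p$-linear model [BF17]. We need only the following consequence of left linearity. For $\mathcal E$ it is also clear directly, since each object is an $H$-module.

**Lemma 2.3.** *In a left $R$-linear theory $\mathcal T$, each spectrum $\hom(x,y)$ admits an $HR$-module structure.*

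*Proof.* Precomposition is linear, so $\mathcal T(-,y)$ is a simplicial functor into simplicial $R$-modules. It induces a functor into connective $HR$-modules that lifts $\operatorname{Map}(-,y)$ and hence preserves finite products. By uniqueness of lifts, its underlying spectrum is $\hom(-,y)$. ∎

### 2.3. The stable form

Stably, the tight maps are the maps of $HR$-modules and the loose maps are the maps of underlying spectra. The tensor product is $M\wedge N$, with $HR$ acting through $M$, and $Q=HR\wedge-$. The loose endomorphisms of the unit form the ring spectrum $\operatorname{End}(HR)$. The tensor powers of the unit form the cosimplicial $E_\infty$-ring
$$A^\bullet,\qquad A^s=HR^{\wedge(s+1)}.$$
We work with $A^\bullet$ directly, so no theory of skew monoidal $\infty$-categories is required.

### 2.4. Graded rings

Since $\mathbb Z$ is the free grouplike $E_1$-monoid on one generator, $t\mapsto S^t$ is a monoidal functor. It extends to a monoidal left adjoint from graded spectra to spectra, whose right adjoint $Y\mapsto(\Sigma^{-t}Y)_t$ is lax monoidal. Hence so are the functors
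$$(WY)_t=\tau_{\ge0}\Sigma^{-t}Y,\qquad W_nY=\tau_{<n}WY .$$

For $m\geq0$ we have $\pi_m(WY)_t=\pi_{t+m}Y$. If $Y$ is a ring spectrum, the product on these groups is that of $\pi_*Y$ up to sign. Let $\lambda\in\pi_1(WY)_{-1}$ correspond to $1\in\pi_0Y$. Multiplication by $\lambda^m$ identifies $\pi_0(WY)_{t+m}$ with $\pi_m(WY)_t$. If $Y$ is a DG algebra, the same formulas define a bigraded DG algebra.

The functor $y\mapsto(\Sigma^{-t}\operatorname{map}(H,y))_t$ identifies $\mathcal E$ with the finitely generated free graded modules over the graded endomorphism ring of $H$. Passing to the connective cover of this ring does not change the mapping spaces. Therefore:

> $\mathcal E^{(n)}$ is the $\infty$-category of finitely generated free graded $W_n\operatorname{End}(H)$-modules. $\qquad(2.1)$

## 3. Linearity of truncated loose maps

In this section we construct a functor that is defined on all loose multimaps and makes them linear in every variable. We then identify the ring over which they become linear.

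For a connective spectrum $Y$ put
$$\Phi_nY=\operatorname{Tot}\,\tau_{<n}(Y\wedge A^\bullet),\qquad \mathcal O_n=\Phi_nS=\operatorname{Tot}\,\tau_{<n}A^\bullet .$$

**Proposition 3.1.** *$\mathcal O_n$ is an $E_\infty$-ring, and $\Phi_n$ is a lax symmetric monoidal functor from $\mathrm{Sp}_{\ge0}$ to $\mathcal O_n$-modules. There is a monoidal transformation $\tau_{<n}Y\to\Phi_nY$ of underlying spectra, which is invertible whenever $Y$ admits an $HR$-module structure.*

*Proof.* Each of $-\wedge A^\bullet$, $\tau_{<n}$ and $\operatorname{Tot}$ is lax symmetric monoidal. So is their composite, which therefore lifts to modules over its value at the unit. The coaugmentation $S\to A^\bullet$ induces the transformation.

If $Y$ is a module, the left unit map $QY\to Y$ supplies extra codegeneracies for $Y\to Y\wedge A^\bullet$. A split cosimplicial object remains a limit diagram under any functor [HA, §4.7.2], and in particular under $\tau_{<n}$. ∎

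**Proposition 3.2.** *Let $R$ be a subring of $\mathbb Q$, or $\mathbb Z/m$ with $m\ge2$. Let $\ell\le\infty$ be the least prime not invertible in $R$. For $n\le2\ell-2$ the ring $\mathcal O_n$ is discrete. It is $R$ in the first case and $\mathbb Z/m^n$ in the second.*

*Proof.* Let $Z$ be $\mathbb Z$ with the primes below $\ell$ inverted. By Serre's theorem, the correspondingly localised sphere has no homotopy in degrees $0<t<2\ell-3$. Hence the multiplication $HZ^{\wedge(s+1)}\to HZ$ has $(2\ell-2)$-connective fibre.

Tensoring with $A^s$ over $HZ^{\wedge(s+1)}$ shows that the map
$$A^s\to T^s:=R\otimes^{\mathbb L}_{\mathbb Z}\cdots\otimes^{\mathbb L}_{\mathbb Z}R\qquad(s+1\text{ factors})$$
also has $(2\ell-2)$-connective fibre. Thus $\mathcal O_n=\operatorname{Tot}\tau_{<n}T^\bullet$. For $R\subseteq\mathbb Q$ the object $T^\bullet$ is constant, and we are done.

For $R=\mathbb Z/m$, the partial totalisation $\operatorname{Tot}_sT^\bullet$ is the cofibre of $(m\mathbb Z)^{\otimes(s+1)}\to\mathbb Z$, namely $\mathbb Z/m^{s+1}$ [MNN, Proposition 2.14]. The fibre of $\operatorname{Tot}_s\to\operatorname{Tot}_{s-1}$ is $\Sigma^{-s}N^s$, where $N^s$ is the normalised summand of $T^s$. So $N^s$ is concentrated in degree $s$.

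Truncation commutes with passage to this summand. It therefore leaves $N^s$ unchanged for $s<n$ and kills it for $s\ge n$. Hence $\mathcal O_n\simeq\operatorname{Tot}_{n-1}T^\bullet=\mathbb Z/m^n$, compatibly with the unit. ∎

Combining the two propositions gives our first main result.

**Theorem 3.3.** *Let $\mathcal T$ be a left $R$-linear theory, or any small additive $\infty$-category whose homs admit $HR$-module structures. For every $n$, the $\infty$-category $\mathcal T^{(n)}$ is enriched in $\mathcal O_n$-modules.*

*If $R$ and $n$ are as in Proposition 3.2, then $\mathcal T^{(n)}$ is strictifiable over $R$ or $\mathbb Z/m^n$ respectively. In particular, for $R=\mathbb F_p$ and $n\le2p-2$ it is strictifiable over $\mathbb Z/p^n$.*

*Proof.* Change base along $\Phi_n$. By Lemma 2.3 and Proposition 3.1, the resulting functor $\tau_{<n}\mathcal T\to\Phi_n\mathcal T$ is an equivalence on all homs. If $\mathcal O_n$ is discrete, we may rectify $\Phi_n\mathcal T$ to a DG-category. Its hom complexes have homology in degrees $0,\dots,n-1$, so we may truncate them to those degrees. ∎

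**Remark 3.4.** Applying $\Phi_n$ degreewise to $W\operatorname{End}(H)$ shows, in the same way, that $W_n\operatorname{End}(H)$ is a bigraded DG algebra over $\mathbb Z/p^n$ for $n\le2p-2$. Since $\Phi_n$ is lax symmetric monoidal, it applies equally to modules and to algebras over operads.

## 4. The obstruction beyond order $2p-2$

From now on $R=\mathbb F_p$. In this section we show that a strictification of $\mathcal E^{(n)}$ forces the truncated loose maps themselves to be linear, and read off the restrictions that follow. We write $\mathcal D(k)$ for the derived $\infty$-category of $k$.

**Lemma 4.1.** *Let $\mathcal B$ be a non-negatively graded DG-category over $k$ whose underlying $\infty$-category $\mathcal A$ is additive. Then every additive functor $\mathcal A\to\mathrm{Sp}$ lifts to $\mathcal D(k)$.*

*Proof.* A covariant DG-module over $\mathcal B$ induces a functor $\mathcal A\to\mathcal D(k)$. This functor is additive, since direct sums in $H_0\mathcal B$ are characterised by equations. Forgetting to spectra gives a functor
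$$U\colon\mathcal D(\mathcal B)\to\operatorname{Fun}^{\mathrm{add}}(\mathcal A,\mathrm{Sp})$$
that preserves colimits. It suffices to show that $U$ is an equivalence.

The identity of $a$ gives a map $\hom(a,-)\to U\mathcal B(a,-)$. Both sides are connective and the map is invertible on $\Omega^\infty$, so it is invertible. The objects $\mathcal B(a,-)$ and $\hom(a,-)$ are compact generators of the source and target of $U$, and both corepresent evaluation at $a$. Hence $U$ is an equivalence. ∎

**Theorem 4.2.** *$\mathcal E^{(n)}$ is strictifiable over a commutative ring $k$ if and only if $n\le2p-2$ and there is a ring homomorphism $k\to\mathbb Z/p^n$.*

*Proof.* Sufficiency follows from Theorem 3.3 by restriction of scalars.

Conversely, suppose that $\mathcal E^{(n)}$ is strictifiable over $k$. Consider the additive functor $F(y)=\tau_{<n}\tau_{\ge0}y$ on $\mathcal E$. Mapping spaces between spectra concentrated in degrees $[0,n)$ are $(n-1)$-truncated, so $F$ factors through $\mathcal E^{(n)}$. By Lemma 4.1 it lifts to $\mathcal D(k)$.

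Let $\mathcal E'\subset\mathcal E$ consist of the objects concentrated in degrees $[0,n)$. On $\mathcal E'$ the functor $F$ is the inclusion into spectra. So every diagram in $\mathcal E'$ lifts to $\mathcal D(k)$.

If $n\ge2p-1$, then $\mathcal E'$ contains the operation $P^1\colon H\to\Sigma^{2p-2}H$, read as $Sq^2$ when $p=2$. It therefore lifts to $\mathcal D(\mathbb Z)$, where it is an element of $\operatorname{Ext}^{2p-2}_{\mathbb Z}(\mathbb F_p,\mathbb F_p)=0$. But $P^1\ne0$. Hence $n\le2p-2$.

Finally, $\tau_{<n}A^\bullet$ is a diagram in $\mathcal E'$, since each $A^s$ is a connective $H$-module of finite type. Its limit therefore lifts to $\mathcal D(k)$. By Proposition 3.2 this limit is $\mathbb Z/p^n$. The resulting $k$-module structure is a ring homomorphism $k\to\operatorname{End}_{\mathbb Z}(\mathbb Z/p^n)=\mathbb Z/p^n$. ∎

**Remark 4.3.** For $p=2$ and $n\ge3$, the obstruction is already visible in the triangulated category of finite twisted complexes over $\mathcal E^{(n)}$. The functor $F$ extends to an exact functor on this category. Let $X$ be the fibre of $Sq^2$ there. Then $\eta$ acts nontrivially on $\pi_0FX$, so $\pi_1(FX/2)=\mathbb Z/4$ and $2\cdot\mathrm{id}_{X/2}\ne0$. This cannot happen in an algebraic triangulated category [Sc]. So the conclusion holds for any notion of equivalence that preserves this triangulated category.

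## 5. An algebraic model of the weak map classifier

In this section $p$ is odd and $q=2p-2$. We construct an algebraic analogue $B^\bullet$ of $A^\bullet$ and exhibit it as the associated graded of a filtration on $A^\bullet$. We then split the filtration to order $p-2$.

### 5.1. A differential graded Hopf algebroid

Put $L^s=\pi_*MU^{\wedge(s+1)}$, $L=L^0$ and $\Gamma=L^1$. The vertices of $[s]$ give $s+1$ maps $L\to L^s$. Set $x_0=p$. By Milnor's computation (see [Ra, §3.1]) there are polynomial generators $x_i$ of $L$, with $|x_i|=2i$ for $i\geq1$, such that the Hurewicz map
$$L\to H_*(MU;\mathbb F_p)=\mathbb F_p\otimes_L\Gamma$$
has the following two properties.

- It kills $x_i$ whenever $i=p^j-1$.
- The images of the other $x_i$, together with elements $\xi_j$ of degree $2p^j-2$ for $j\ge1$, are polynomial generators.

Let $K=L\otimes\Lambda[e_0,e_1,\dots]$, with $de_i=x_i$, be the Koszul resolution of $\mathbb F_p$. Define a cosimplicial commutative DG algebra by
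$$B^s=L^s\otimes_{L^{\otimes(s+1)}}K^{\otimes(s+1)} .$$
It has a second grading by *weight*, which the differential preserves. An element of $L^s$ has weight equal to its degree, and $e_i$ has degree $2i+1$ and weight $2i$.

Write $C=B^1=K\otimes_L\Gamma\otimes_LK$. Then $(K,C)$ is a DG Hopf algebroid, and $B^s=C\otimes_K\cdots\otimes_KC$ with $s$ factors. As $\Gamma$ is free over $L$ on either side, $C$ is semi-free over $K$ on either side.

Like any Hopf algebroid, $(K,C)$ determines a skew monoidal structure on modules [Sz], whose weak map classifier is $-\otimes_KC$. The loose endomorphisms of the unit form the DG algebra
$$D=\operatorname{Hom}_K(C,K),\qquad f\cdot g=f\circ(g\otimes1)\circ\Delta ,$$
where $\operatorname{Hom}_K$ denotes the complex of right $K$-linear maps.

**Lemma 5.1.** *We have $H_*B^s\cong(\mathbb F_p[\xi_1,\xi_2,\dots]\otimes\Lambda[\epsilon_0,\epsilon_1,\dots])^{\otimes s}$. Both $\xi_j$ and $\epsilon_j$ have weight $2p^j-2$, and their degrees are $2p^j-2$ and $2p^j-1$ respectively.*

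*Proof.* $C$ is quasi-isomorphic to $\mathbb F_p\otimes_KC$, the Koszul complex of the Hurewicz images of the $x_i$. The nonzero images form a regular sequence. The zero ones contribute the classes $\epsilon_j=e_{p^j-1}$. The general case follows by the Künneth theorem over $K\simeq\mathbb F_p$. ∎

### 5.2. A filtration on the powers of the unit

Filtrations are decreasing and indexed by weight.

**Proposition 5.2.** *There is a cosimplicial filtered $E_\infty$-ring $X^\bullet$ with the following properties.*

1. *Its underlying object is $A^\bullet$, and its associated graded is $B^\bullet$.*
2. *$X^s_w$ is connective and $w$-connective. If $q$ divides $w$, then $X^s_{w+1}\simeq X^s_{w+q}$.*
3. *$\pi_*X^s_w\to\pi_*A^s$ is injective, and $\pi_*X^s_w\to\pi_*B^s_w$ is surjective with kernel $\pi_*X^s_{w+1}$.*

*Proof.* The Whitehead filtration $\tau_{\ge*}$ is lax symmetric monoidal. Using the $E_\infty$-map $MU\to H$, form the pushout of cosimplicial filtered $E_\infty$-rings
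$$X^s=\tau_{\ge*}(MU^{\wedge(s+1)})\ \otimes_{(\tau_{\ge*}MU)^{\otimes(s+1)}}\ (\tau_{\ge*}H)^{\otimes(s+1)} .$$
The underlying object and associated graded functors are symmetric monoidal and preserve colimits. So the underlying object is $A^\bullet$.

The associated graded of the Whitehead filtration of an $E_\infty$-ring is concentrated in degree $w$ in each weight $w$. It is therefore determined, functorially, by the graded ring of homotopy groups. Hence $\operatorname{gr}X^s$ is obtained from $L^s$ by derived base change along $L\to\mathbb F_p\simeq K$ at each of its $s+1$ vertices. The universal property of the pushout gives a cosimplicial map to the strict base change $B^\bullet$. This is an equivalence because $K$ is semi-free over $L$, which proves (1).

The connectivity conditions in (2) are preserved by tensor products and colimits. By Lemma 5.1, $B^s_w$ is acyclic unless $w$ is a non-negative multiple of $q$. This gives the rest of (2), and shows that $X^s_w=A^s$ for $w\le0$.

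The filtration is thus finite on each homotopy group, and there is a convergent spectral sequence $H_*B^s\Rightarrow\pi_*A^s$. By Lemma 5.1 and Milnor's description of the dual Steenrod algebra, the two sides have the same finite order in each degree. So it collapses, which is (3). ∎

### 5.3. Splitting the filtration

We now discard the weights not divisible by $q$, which does not change $B^\bullet$ up to equivalence. Applying $W$ in each weight turns a weight-graded ring spectrum into a bigraded one, with indices $(t,w)$. We call $t-w$ the *excess* of the bidegree.

Let $G^a=WB^a$. By Lemma 5.1 and Section 2.4, the $\mathbb F_p$-algebra $\pi_*G^a$ has three kinds of generators:

| generator | homotopical degree | excess |
|---|---|---|
| copies of $\xi_j$ | $0$ | $0$ |
| copies of $\epsilon_j$ | $0$ | $1$ |
| $\lambda$ | $1$ | $-1$ |

The relations say that distinct generators commute up to sign and that each $\epsilon_j$ squares to zero. The ordered monomials form a basis, so the algebra is Koszul with respect to word length [Pr]. The subring $\pi_0G^a$ lies in degrees $t\ge0$, and is $\mathbb F_p$ in degree $t=0$.

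The associative cotangent complex of a ring spectrum $G$ is the bimodule $\mathbb L_G=\operatorname{fib}(G\otimes G\to G)$ [HA, 7.3.5.1].

**Lemma 5.3.** *Let $G=G^a$ and $c\ge1$. Let $M$ be a discrete bigraded $G$-bimodule that is bounded below in $t$ and vanishes in excess less than $c$. Then $\pi_i\operatorname{map}(\mathbb L_G,M)=0$ for $i>1-c$.*

*Proof.* Since $M_{0,0}=0$, we have $\operatorname{map}(\mathbb L_G,M)\simeq\Sigma\operatorname{map}(G,M)$, where maps are taken in bimodules. We must show that $\operatorname{map}(G,M)$ is $(-c)$-truncated.

Filtering by $t$ exhibits $M$ as the limit of a tower of iterated extensions of bimodules on which $G$ acts through $\mathbb F_p$. Truncatedness is preserved by extensions and limits. We may therefore assume that $M$ is such a bimodule. Then
$$\operatorname{map}(G,M)\simeq\operatorname{map}_{H\wedge H}(H\otimes_GH,\,M),$$
where $H$ is placed in bidegree $(0,0)$.

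By Koszulness, $\operatorname{Tor}_r^{\pi_*G}(\mathbb F_p,\mathbb F_p)$ embeds in the span of the words of length $r$ in the generators. It thus has excess at most $r$, and in the Tor spectral sequence it contributes to homotopical degrees at least $r$. Hence $(H\otimes_GH)_{t,w}$ is $(t-w)$-connective.

The displayed mapping spectrum is a product over the bidegrees in which $M$ is nonzero. Each factor consists of maps from a $c$-connective module to a discrete one, and so is $(-c)$-truncated. ∎

**Proposition 5.4.** *For $n\le p-2$ there is an equivalence $\varphi\colon W_nB^\bullet\simeq W_nA^\bullet$ of cosimplicial graded ring spectra, where the weight grading of $B^\bullet$ is forgotten. It preserves $\lambda$.*

*Proof.* Regard $X^\bullet$ as a weight-graded ring and put $Y^\bullet=WX^\bullet$. The projection to the associated graded gives a map $Y^\bullet\to G^\bullet$. We claim that for all $a,b$ the induced map of spaces of bigraded ring maps
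$$\operatorname{Map}(G^a,\tau_{<n}Y^b)\longrightarrow\operatorname{Map}(G^a,\tau_{<n}G^b)\tag{5.1}$$
is an equivalence.

By Proposition 5.2, the map $\pi_mY^b\to\pi_mG^b$ is surjective, and its kernel is
$$(M_m)_{t,w}=\pi_{t+m}X^b_{w+q}.$$
This vanishes unless $t\ge-m$ and $t-w\ge q-m$. For $0\le m\le n$ put
$$Y(m)=\tau_{<m}Y^b\times_{\tau_{<m}G^b}\tau_{<n}G^b .$$
These connective rings interpolate between $Y(0)=\tau_{<n}G^b$ and $Y(n)=\tau_{<n}Y^b$. The fibre of $Y(m+1)\to Y(m)$ is $\Sigma^mM_m$. It suffices to show that $\operatorname{Map}(G^a,-)$ inverts each of these maps.

For $m=0$ we obtain a pullback of the map of sets
$$\operatorname{Hom}(\pi_0G^a,\pi_0Y^b)\to\operatorname{Hom}(\pi_0G^a,\pi_0G^b).$$
The generators and relations of $\pi_0G^a$ have excess at most $2$, while $M_0$ vanishes in excess below $q>2$. So this map is a bijection.

For $m\ge1$, the fibre $\Sigma^mM_m$ is concentrated in one positive degree. Hence $Y(m+1)\to Y(m)$ is a square-zero extension [HA, 7.4.1.26]. The space of lifts of a given map $G^a\to Y(m)$ is then a path space in
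$$\Omega^\infty\operatorname{map}(\mathbb L_{G^a},\Sigma^{m+1}M_m).$$
By Lemma 5.3 with $c=q-m$, this mapping spectrum has no homotopy above degree $2m+2-q$. As $m\le n-1\le p-3$, that degree is negative. So the space of lifts is contractible, proving the claim.

A space of maps between cosimplicial objects is the end of the levelwise mapping spaces. Hence (5.1) is also an equivalence for cosimplicial maps. Lifting the truncation map $G^\bullet\to\tau_{<n}G^\bullet$ gives a cosimplicial ring section
$$\sigma\colon\tau_{<n}G^\bullet\to\tau_{<n}Y^\bullet$$
of the projection. The maps $X_w^\bullet\to A^\bullet$ assemble into a ring map $\bigoplus_wX^\bullet_w\to A^\bullet$. Summing $\sigma$ over the weights and composing with this map defines $\varphi$.

On homotopy groups, $\varphi$ sends the weight $w$ summand into filtration $w$ and induces the identity on the associated graded. The filtration is finite in each degree, so $\varphi$ is an equivalence. Finally, $\lambda$ corresponds to the unit of $\pi_0B^s_0=\mathbb F_p$, whose only lift to $\pi_0X^s_0=\mathbb F_p$ is the unit. ∎

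## 6. The explicit algebra and the Adams differentials

In this section we show that the loose endomorphisms of the unit can be recovered from its tensor powers, compatibly with truncation. Proposition 5.4 then gives the remaining theorems.

### 6.1. Recovering the loose maps

Let $T^\bullet$ be a cosimplicial ring spectrum, possibly graded. A cosimplicial right $T^\bullet$-module $M$ is *cartesian* if $M^a\otimes_{T^a}T^b\to M^b$ is invertible for every $[a]\to[b]$.

Let $T^+$ be the shifted object $[s]\mapsto T^{[0]\star[s]}=T^{s+1}$, regarded as a $T^\bullet$-module through $d^0$. Write $\operatorname{Op}(T^\bullet)$ for its endomorphism ring, which is graded when $T^\bullet$ is.

**Lemma 6.1.** *If $T^+$ is cartesian, then evaluation in degree $0$, followed by the codegeneracy $T^1\to T^0$, gives an equivalence $\operatorname{Op}(T^\bullet)\simeq\operatorname{map}_{T^0}(T^1,T^0)$.*

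*Proof.* For a cartesian module $M$, put $N^s=\operatorname{map}_{T^s}(M^s,T^s)$. Then
$$\operatorname{map}(M,T^+)\simeq\operatorname{Tot}_{[s]}\operatorname{map}_{T^s}(M^s,T^{s+1})\simeq\operatorname{Tot}N^+ .$$
The shifted object $N^+$ is split over $N^0$. So the codegeneracy identifies its totalisation with $N^0$. Now take $M=T^+$. ∎

Both $A^+$ and $B^+$ are cartesian. For $A^+$ this is because $A^{s+1}=H\wedge A^s$. For $B^+$ it is because $(K,C)$ is a Hopf algebroid with $C$ semi-free over $K$.

The ring $\operatorname{End}(H)$ acts on $A^+$ through the extra smash factor. The DG algebra $D$ acts on $B^+$ as the algebra of endomorphisms of the cofree comodule $C$. Under Lemma 6.1, the resulting ring maps become the equivalences
$$\operatorname{map}(H,H)\simeq\operatorname{map}_H(H\wedge H,H),\qquad \operatorname{Hom}_K(C,K)\simeq\mathbb R\!\operatorname{Hom}_K(C,K).$$
Hence we have equivalences of ring spectra
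$$\operatorname{End}(H)\simeq\operatorname{Op}(A^\bullet),\qquad D\simeq\operatorname{Op}(B^\bullet).\tag{6.1}$$

**Lemma 6.2.** *Let $T^\bullet$ be ungraded, with $T^+$ cartesian and $\pi_*T^0=\mathbb F_p$ concentrated in degree $0$. Then $W_n\operatorname{Op}(T^\bullet)\simeq\operatorname{Op}(W_nT^\bullet)$ as graded ring spectra.*

*Proof.* As $W_n$ is lax monoidal, $W_n\operatorname{Op}(T^\bullet)$ acts on the module $W_n(T^+)=(W_nT^\bullet)^+$. This gives a ring map to $\operatorname{Op}(W_nT^\bullet)$.

Choose a basis of $\pi_*T^1$, with elements in degrees $t_j$. Since $T^+$ is cartesian, the image of this basis along any vertex of $[s]$ freely generates $T^{s+1}$ over $T^s$. By inspection of homotopy groups, it also freely generates $W_nT^{s+1}$ over $W_nT^s$. So $(W_nT^\bullet)^+$ is cartesian.

Applying Lemma 6.1 on both sides and evaluating on the basis identifies our map with the canonical map
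$$W_n\prod_j\Sigma^{-t_j}T^0\longrightarrow\prod_jW_n\Sigma^{-t_j}T^0 .$$
This is an equivalence, since homotopy groups commute with products. ∎

### 6.2. The main theorems

**Theorem 6.3.** *For $n\le p-2$ there is an equivalence of graded ring spectra*
$$W_n\operatorname{End}(H)\simeq W_nD .$$
*Consequently $\mathcal E^{(n)}$ is equivalent to the DG-category of finitely generated free graded modules over the bigraded DG algebra $W_nD$.*

*Proof.* By (6.1), Lemma 6.2 and Proposition 5.4,
$$W_n\operatorname{End}(H)\simeq\operatorname{Op}(W_nA^\bullet)\simeq\operatorname{Op}(W_nB^\bullet)\simeq W_nD .$$
The second statement follows from (2.1). ∎

In particular, this gives an explicit model of the secondary Steenrod algebra at every prime $p\ge5$.

The Adams spectral sequence of the sphere is the Bousfield–Kan spectral sequence of $A^\bullet$. That of $B^\bullet$ is the spectral sequence of an explicit double complex of abelian groups.

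**Theorem 6.4.** *Let $p\ge5$. For $2\le r\le p-1$, the $E_r$-pages of the mod $p$ Adams spectral sequence of the sphere and of the spectral sequence of $B^\bullet$ are isomorphic. The isomorphisms commute with $d_r$ for $r\le p-2$.*

*Proof.* Take $n=p-2$. On $\pi_0$, the equivalence $\varphi$ gives cosimplicial isomorphisms $\theta_t\colon\pi_tB^\bullet\cong\pi_tA^\bullet$, and hence an isomorphism of $E_2$-pages. In degree $t$, it is an equivalence
$$\tau_{<t+n}\tau_{\ge t}B^\bullet\simeq\tau_{<t+n}\tau_{\ge t}A^\bullet .$$
Since $\varphi$ is multiplicative and preserves $\lambda$, this equivalence induces $\theta_{t+m}$ on $\pi_{t+m}$ for all $0\le m<n$.

From $E_2$ onwards, the spectral sequence of a cosimplicial spectrum $T^\bullet$ is a reindexing of that of the filtration $\operatorname{Tot}\tau_{\ge t}T^\bullet$ [Le, Proposition 6.3]. Therefore $d_r$, regarded as an additive relation from $E_2^{s,t}$ to $E_2^{s+r,t+r-1}$, depends only on $\tau_{<t+r}\tau_{\ge t}T^\bullet$. So the $\theta_t$ match these relations for $r\le n$. These relations determine the pages up to $E_{n+1}$ and the differentials up to $d_n$. ∎

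**Remark 6.5.** After regrading, the spectral sequence of $B^\bullet$ is the algebraic Novikov spectral sequence; compare [GWX]. Theorem 6.4 thus removes the filtration indeterminacy from Miller's comparison when $p\ge5$, and extends it up to $d_{p-2}$.

We do not know whether the bound $p-2$ in Theorems 6.3 and 6.4 is sharp. For $p-2<n\le2p-2$, Theorem 3.3 provides a DG model but no explicit description of it. Beyond that range there is none, and Theorem 3.3 gives enrichment over the $E_\infty$-ring $\mathcal O_n$ instead.
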